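\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\lin}{\psi^{\mathrm{lin}}}
\newcommand{\gin}{\gamma^{\mathrm{in}}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ran}{\operatorname{ran}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The Bernoulli property of exterior wave maps]{On the Bernoulli property and return to equilibrium for exterior equivariant wave maps}
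\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bringmann constructed an invariant Gibbs measure in each homotopy class of $k$-equivariant wave maps from $\R^3\backslash B(0,1)$ to $\mathbb{S}^3$. For every degree and every $k\geq 1$, we prove that the restrictions of the random solution to a past and a future light cone become independent in total variation as the cones separate. In particular, the flow is ergodic, mixing, and Bernoulli. We also obtain a counterpart of soliton resolution at positive temperature: when incoming thermal radiation is added to any finite-energy initial data, the solution converges in law to the Gibbs measure of its homotopy class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Equivariant wave maps from the exterior of the unit ball in $\R^3$ to $\mathbb{S}^3$ are described by an angle $\phi=\phi(t,r)$ which solves
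\begin{equation}\label{eq:phi}
\partial_t^2\phi-\partial_r^2\phi-\frac2r\partial_r\phi+\frac{\lambda}{2r^2}\sin(2\phi)=0\quad\text{for } r>1,\qquad \phi(t,1)=0.
\end{equation}
Here $\lambda=k(k+1)$, and $k\geq1$ is the equivariance index. A solution with finite energy tends to $n\pi$ as $r\to\infty$, where $n$ is its degree. By symmetry, we may take $n\geq0$. Each degree contains a unique harmonic map $Q=Q_{n,k}$, and every finite-energy solution of degree $n$ scatters to $Q$ \cite{LS13,KLS14,KLLS15}.

The statistical mechanics of \eqref{eq:phi} was initiated by Bringmann. In his theorem, the state space $\mathcal{S}_{n,k}$ consists of all $(\phi_0,\phi_1)$ for which $r(\phi_0-Q,\phi_1)$ lies in a weighted H\"older space $E$, which we recall in Section \ref{sec:prep}.

\begin{theorem}[\cite{Br22}]\label{thm:Br}
Let $n\geq0$ and $k\geq1$. Then \eqref{eq:phi} generates a global flow $\Phi_t$ on $\mathcal{S}_{n,k}$, and there is a Gibbs measure $\mu=\vec\mu_{n,k}$ on $\mathcal{S}_{n,k}$ which is invariant under $\Phi_t$.
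\end{theorem}

Invariance implies recurrence, and in \cite{Br22} this is used to show that soliton resolution fails almost surely. Invariance does not tell us what happens instead. It leaves open whether time averages agree with Gibbs averages, whether correlations decay, and whether other states relax to $\mu$.

Few results of this kind are known for Hamiltonian PDEs. For linear wave equations, convergence to statistical equilibrium was shown in \cite{DKRS02}. Jak\v{s}i\'c and Pillet \cite{JP98} proved mixing for a finite-dimensional system coupled to a linear field. McKean \cite{McK95} proposed a proof of ergodicity for the sinh-Gordon equation on the line, but one step remained open (see the discussion in \cite{ZL26}). Very recently, Zhang and Liu \cite{ZL26} used integrability to prove that the white noise KdV flow on the line is mixing, as conjectured in \cite{KMV20}. The work on Gibbs measures near topological solitons that followed \cite{Br22}, such as \cite{SSS25}, concerns the structure of the measures rather than their ergodicity.

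In this article, we answer the three questions above for \eqref{eq:phi}. The future and past light cones of the boundary point $(\tau,1)$ are
\[
J^+_\tau:=\{(t,r)\colon t\geq\tau+(r-1)\}\qquad\text{and}\qquad J^-_\tau:=\{(t,r)\colon t\leq\tau-(r-1)\}.
\]
For initial data drawn from $\mu$ and $T>0$, we let $m_T$ be the joint law of $\phi|_{J^-_{-T}}$ and $\phi|_{J^+_T}$, and we let $m_T^-$ and $m_T^+$ be its marginals. We set
\[
\beta(T):=\sup_A\big|m_T(A)-(m_T^-\otimes m_T^+)(A)\big|.
\]

\begin{theorem}\label{thm:main}
For all $n\geq0$ and $k\geq1$, the following holds.
\begin{enumerate}[label=(\roman*)]
\item For every $T>0$, the measure $m_T$ is absolutely continuous with respect to $m_T^-\otimes m_T^+$.
\item The flow is absolutely regular, that is, $\lim_{T\to\infty}\beta(T)=0$.
\item The system $(\mathcal{S}_{n,k},\mu,\Phi_t)$ is a Bernoulli flow of infinite entropy. It is therefore isomorphic to the time shift of white noise on $\R$. In particular, it is ergodic, mixing of all orders, and a Kolmogorov flow.
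\end{enumerate}
\end{theorem}

\begin{remark}
We are not aware of an earlier proof of the Bernoulli property for the Gibbs measure of a nonlinear Hamiltonian PDE. No smallness of the temperature or of the nonlinearity is assumed. Our argument is qualitative, and the rate at which $\beta(T)$ decays remains open.
\end{remark}

Our second theorem concerns initial states which are singular with respect to $\mu$. From now on, we write $\phi=Q+r^{-1}\psi$ and use this to identify $\mathcal{S}_{n,k}$ with $E$. For large $r$, the equation for $\psi$ is close to
\begin{equation}\label{eq:lin}
\partial_t^2\psi-\partial_r^2\psi+\lambda r^{-2}\psi=0,\qquad\psi(t,1)=0.
\end{equation}
We denote the solution of \eqref{eq:lin} with data $\omega$ by $\lin_\omega$. The energy space $H:=\dot H^1_0\times L^2$ on $(1,\infty)$ carries the norm
\[
\|\eta\|_H^2:=\int_1^\infty\big((\partial_r\eta_0)^2+\lambda r^{-2}\eta_0^2+\eta_1^2\big)\,dr,
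\]
and it corresponds to the finite-energy data of degree $n$. We define
\[
\Z^\pm_\tau:=\{\eta\in H\colon\lin_\eta=0\text{ in }J^\pm_\tau\}.
\]
Let $\gamma$ and $\gin_\tau$ be the centered Gaussian measures on $E$ with Cameron--Martin spaces $H$ and $\Z^-_\tau$, respectively. Thus $\gamma$ is the Gibbs measure of \eqref{eq:lin}, and $\gin_\tau$ describes the thermal radiation which reaches the obstacle after time $\tau$. Finally, $\F^\pm_\tau$ is the $\sigma$-algebra on $E$ generated by the restriction of the nonlinear solution to $J^\pm_\tau$.

\begin{theorem}[Return to equilibrium]\label{thm:return}
Let $n\geq0$, $k\geq1$, and $L\geq0$. Let $\omega_0\in E$, and assume that $\lin_{\omega_0}$ agrees with a finite-energy solution of \eqref{eq:lin} in some future cone. If $\omega$ has law $\gin_L$ and $\mu'$ is the law of $\omega_0+\omega$, then
\[
\lim_{T\to\infty}\ \sup_{A\in\F^+_T}|\mu'(A)-\mu(A)|=0.
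\]
In particular, on every bounded interval the law of $\Phi_t(\omega_0+\omega)$ converges in total variation to the corresponding marginal of $\mu$ as $t\to\infty$.
\end{theorem}

The hypothesis holds for all finite-energy data, for all compactly supported $\omega_0\in E$ (Remark \ref{rem:compact}), and for outgoing waves of any size. Since $L$ is arbitrary, the thermal radiation may start as far from the obstacle as we like.

The proof of Theorem \ref{thm:main} has three steps. In the first step (Sections \ref{sec:Gauss} and \ref{sec:wedge}), we work in the wedge between the two cones. There, the nonlinearity acts as a Cameron--Martin shift with Hilbert--Schmidt derivative. Since $k$ is an integer, the two cones are coupled under \eqref{eq:lin} through only $k$ degrees of freedom.

In the second step (Section \ref{sec:nonrad}), we show that the data on the two cones can be varied independently. The obstruction is a solution of the linearized equation which carries no radiation through the wedge. Non-radiative solutions are familiar from the channels of energy method \cite{KLS14,KLLS15}. Here, the linearized potential is large and time-dependent, and we exclude them using the \emph{roughness} of the Gibbs solution. The underlying principle is the pathwise Doob--Meyer theorem of Hairer--Pillai \cite{HP13} and Friz--Shekhar \cite{FS13}.

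In the third step (Section \ref{sec:past}), we combine the change of variables formula of \"Ust\"unel and Zakai \cite{UZ94} with an argument in the spirit of Hopf \cite{H39}. A different Hopf-type argument appears in \cite{ZL26}. The passage from absolute continuity to absolute regularity is close to a theorem of Berbee \cite{Be79}.

As a consequence of Theorem \ref{thm:main}, we obtain the following description of typical solutions.

\begin{corollary}\label{cor:dense}
For $\mu$-almost every $\omega$, the measures $T^{-1}\int_0^T\delta_{\Phi_t\omega}\,dt$ converge weakly to $\mu$ as $T\to\pm\infty$, and both half-orbits of $\omega$ are dense in $\mathcal{S}_{n,k}$. Furthermore, $\mu$ is the only invariant probability measure which is absolutely continuous with respect to $\gamma$.
\end{corollary}

\section{Preparations}\label{sec:prep}

This section fixes notation, records what we use from \cite{Br22}, and proves two lemmas on wave equations. Results quoted from probability and ergodic theory are stated in Appendix \ref{app}.

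\subsection{Notation}
Implicit constants may depend on $n$, $k$, and the parameters $\delta$ and $T$ below. We write $\ll$ for absolute continuity and $\simeq$ for equivalence of measures. The null coordinates are
\[
u:=t-(r-1),\qquad v:=t+(r-1),
\]
and $f[u,v]$ is the value of $f$ at the point with these coordinates. The boundary $r=1$ is $\{u=v\}$, the cones are $J^+_\tau=\{u\geq\tau\}$ and $J^-_\tau=\{v\leq\tau\}$, and $\Box:=\partial_t^2-\partial_r^2=4\partial_u\partial_v$.

\subsection{Function spaces and the Gibbs measure}
Fix $0<\delta\leq1/10$ and let
\[
\|f\|_*:=\sup_{r\geq1}\frac{|f(r)|}{r^{1/2+\delta}}+\sup_{r>\rho\geq1}\frac{|f(r)-f(\rho)|}{r^{1/2+\delta}|r-\rho|^{1/2-\delta}}.
\]
For $\omega=(\psi_0,\psi_1)$, we put $\Psi_1(r):=\int_1^r\psi_1$ and $\|\omega\|_E:=\|\psi_0\|_*+\|\Psi_1\|_*$. The space $E$ is the completion of $C_c^\infty((1,\infty))^2$ in this norm. It is separable, and $H$ embeds continuously and densely into it. For $\omega\in E$, both $\psi_0$ and $\Psi_1$ are locally $2/5$-H\"older and bounded by $\|\omega\|_Er^{3/5}$.

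For $\eta\in H$, we have $|\eta_0(r)|\leq r^{1/2}\|\eta\|_H$. Summing over an orthonormal basis of $H$ gives
\begin{equation}\label{eq:HS}
\|\eta\mapsto m\eta_0\|_{\HS(H,L^2)}\leq\|r^{1/2}m\|_{L^2}
\end{equation}
for every function $m$. We also recall from \cite{LS13,KLLS15} that $|Q-n\pi|\lesssim r^{-2}$ and that $Q'$ is bounded.

\begin{lemma}[Measure class]\label{lem:class}
It holds that $\mu\simeq\gamma$, and $\mu$ has full support in $E$.
\end{lemma}

\begin{proof}
By \cite[Sections 2--4]{Br22}, $\mu$ has an almost surely positive density with respect to the centered Gaussian measure whose Cameron--Martin space is $H$ with the equivalent squared norm
\[
\|\eta\|_H^2+\int_1^\infty\lambda r^{-2}(\cos(2Q)-1)\eta_0^2\,dr.
\]
The coefficient in the integral is $O(r^{-6})$, so this quadratic form is trace class by \eqref{eq:HS}. Both claims follow from Lemma \ref{lem:Gauss-facts}.
\end{proof}

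Invariance and Lemma \ref{lem:class} are the only properties of $\mu$ used below.

\subsection{Wave equations}
In the unknown $\psi$, equation \eqref{eq:phi} reads
\begin{equation}\label{eq:psi}
\Box\psi+F(r,\psi)=0,\qquad F(r,\psi):=\frac{\lambda}{2r}\big(\sin(2Q+2\psi/r)-\sin(2Q)\big).
\end{equation}
Note that $|F|\leq\lambda/r$ and $|\partial_\psi F|\leq\lambda/r^2$. The flow $S(t)$ of \eqref{eq:lin} is unitary on $H$. By the linear estimates in \cite[Section 5]{Br22}, it is also bounded on $E$, locally uniformly in $t$.

To $\omega\in E$ we associate the locally $2/5$-H\"older function
\[
p(s)=p_\omega(s):=\tfrac12\operatorname{sgn}(s)\psi_0(1+|s|)+\tfrac12\Psi_1(1+|s|),\qquad s\in\R.
\]
By d'Alembert's formula, the solutions of \eqref{eq:psi} and \eqref{eq:lin} both have the form
\begin{equation}\label{eq:dA}
\psi[u,v]=p(v)-p(u)+R[u,v],
\end{equation}
where $R$ is locally Lipschitz and $R[s,s]=0$. For $u\leq u'\leq v\leq v'$, solutions of \eqref{eq:psi} satisfy
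\begin{equation}\label{eq:rect}
\psi[u',v']-\psi[u,v']-\psi[u',v]+\psi[u,v]=-\frac14\iint_{[u,u']\times[v,v']}F(r,\psi).
\end{equation}

\begin{lemma}[Characteristic data]\label{lem:char}
The restriction of a solution of \eqref{eq:psi} or \eqref{eq:lin} to $J^+_\tau$ is a continuous function of its trace on the ray $\{u=\tau\}$, in the locally uniform topologies. The same holds for $J^-_\tau$ and the ray $\{v=\tau\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:rect} and the boundary condition,
\[
\psi[u,v]=\psi[\tau,v]-\psi[\tau,u]-\frac14\iint_{[\tau,u]\times[u,v]}F(r,\psi)
\]
in $J^+_\tau$. This is a Volterra equation with a Lipschitz nonlinearity, so Gronwall's inequality applies. The other cases are identical.
\end{proof}

\begin{lemma}[Growth outside the cones]\label{lem:growth}
Let $T\geq0$ and $\omega\in E$. If $r-1\geq|t|-T$, then $|\lin_\omega(t,r)|\lesssim\|\omega\|_E\,r^{3/5}$.
\end{lemma}

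\begin{proof}
By time reversal, density, and the boundedness of $S(t)$ for $|t|\leq T$, we may assume that $\omega$ is smooth and $0\leq t\leq r-1$. The Riemann function of \eqref{eq:lin} is given by the Legendre polynomial $P_k$ (see \cite{C58}). Thus
\[
\lin_\omega(t,r)=\frac{\psi_0(r+t)+\psi_0(r-t)}2+\frac12\int_{r-t}^{r+t}\Big(P_k(z)\psi_1(\rho)-\frac{t}{r\rho}P_k'(z)\psi_0(\rho)\Big)d\rho,
\]
where $z=(r^2+\rho^2-t^2)/(2r\rho)$. On the domain of integration, $0\leq z\leq1$ and $|\partial_\rho z|\leq2/\rho$. We integrate by parts in the $\psi_1$-term. The boundary terms are $O(\|\omega\|_Er^{3/5})$, and the remaining integrals are $O(\|\omega\|_E\int_0^{2r}\rho^{-2/5}d\rho)$.
\end{proof}

\section{Gaussian measures}\label{sec:Gauss}

In this section, we study the linear equation. Fix $\sigma<\tau$ and abbreviate $\Z^-:=\Z^-_\sigma$ and $\Z^+:=\Z^+_\tau$. Let $\Gamma^-\omega$ and $\Gamma^+\omega$ be the traces of $\lin_\omega$ on $\{v=\sigma\}$ and $\{u=\tau\}$, and let $\Gamma:=(\Gamma^-,\Gamma^+)$. These maps are continuous on $E$. By Lemma \ref{lem:char}, the kernel of $\Gamma^\pm$ in $H$ is $\Z^\pm$. We let $\Pi_\pm$ be the orthogonal projection of $H$ onto $(\Z^\pm)^\perp$.

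\begin{proposition}[Linear past and future]\label{prop:Gauss}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item There are bounded operators $\theta_\pm\colon H\to\Z^\mp$ with $\theta_++\theta_-=\Id$.
\item It holds that $\Gamma_\#\gamma\simeq\Gamma^-_\#\gamma\otimes\Gamma^+_\#\gamma$ and $\Gamma^+_\#\gin_\sigma\simeq\Gamma^+_\#\gamma$.
\end{enumerate}
\end{proposition}

The proof rests on a parametrization of linear waves by their normal derivative at the boundary.

\begin{lemma}[Boundary parametrization]\label{lem:g}
There is an isomorphism $\eta\mapsto g_\eta$ from $H$ onto the Sobolev space $H^k(\R)$ such that
\[
\partial_r\lin_\eta(t,1)=g_\eta^{(k)}(t)\qquad\text{and}\qquad\|\eta\|_H^2=\sum_{j=0}^kc_j\int_\R|g_\eta^{(j)}|^2\,dt
\]
for some real constants $c_j$. Moreover, $\eta\in\Z^+_s$ if and only if $g_\eta=0$ on $[s,\infty)$, and $\eta\in\Z^-_s$ if and only if $g_\eta=0$ on $(-\infty,s]$.
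\end{lemma}

\begin{proof}
The Jost solution of the operator $-\partial_r^2+\lambda r^{-2}$ is
\[
f(\xi,r)=e^{i\xi r}\sum_{j=0}^k\frac{(k+j)!}{j!\,(k-j)!}\Big(\frac{i}{2\xi r}\Big)^j.
\]
For real $\xi\neq0$, it has no zeros because the Wronskian of $f$ and $\bar f$ is nonzero. Hence $\xi^{2k}|f(\xi,1)|^2$ is an even polynomial of degree $2k$ which is positive on $\R$.

The Dirichlet operator is positive and has an integrable potential. Normalize its generalized eigenfunctions to have derivative one at $r=1$, and denote the eigenfunction transform by a tilde. By Weyl--Titchmarsh theory \cite[Chapter 9]{T14}, the spectral measure is $w(\xi)\,d\xi$ on $(0,\infty)$, where $w=\frac2\pi\xi^2|f(\xi,1)|^{-2}$. For a dense set of $\eta$, and then for all $\eta$ by continuity, the function $h(t):=\partial_r\lin_\eta(t,1)$ is given by
\[
h(t)=\int_0^\infty\Big(\tilde\eta_0\cos(t\xi)+\tilde\eta_1\frac{\sin(t\xi)}\xi\Big)w\,d\xi.
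\]
Consequently, for an absolute constant $c>0$,
\[
\|\eta\|_H^2=\int_0^\infty(\xi^2\tilde\eta_0^2+\tilde\eta_1^2)\,w\,d\xi=c\int_\R|\hat h(\xi)|^2|f(\xi,1)|^2\,d\xi,
\]
and every real $h$ for which the right-hand side is finite occurs. The first claim follows with $\hat g_\eta:=(i\xi)^{-k}\hat h$.

Viewing $r$ as the evolution variable, d'Alembert's formula gives
\begin{equation}\label{eq:side}
\lin_\eta[u,v]=\frac12\int_u^vh(t)\,dt+\frac14\iint_{u\leq u'\leq v'\leq v}\lambda r^{-2}\lin_\eta\,du'dv'.
\end{equation}
By Gronwall's inequality, $\eta\in\Z^+_s$ if and only if $h=0$ on $(s,\infty)$. This is equivalent to $g_\eta=0$ on $(s,\infty)$, since nonzero polynomials are not square integrable. The argument for $\Z^-_s$ is the same.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Gauss}]
Let $\theta_+$ multiply $g_\eta$ by a smooth function which vanishes on $(-\infty,\sigma]$ and equals one on $[\tau,\infty)$, and let $\theta_-:=\Id-\theta_+$. This proves (i). It also shows that $\ran\Pi_-\cap\ran\Pi_+=(\Z^-+\Z^+)^\perp=\{0\}$.

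By Lemma \ref{lem:g}, the spaces $\Z^-_\tau$ and $\Z^+_\tau$ are orthogonal, and their sum has codimension $k$. Thus $\Z^-_\tau$ has codimension $k$ in $\ran\Pi_+$. Since $\Z^-_\tau\subseteq\Z^-_\sigma=\ker\Pi_-$, the operator $\Pi_-\Pi_+$ has finite rank. As the two ranges intersect trivially, $\|\Pi_-\Pi_+\|<1$.

Under $\gamma$, the linear functionals of $\Gamma^\pm\omega$ span the subspace $\ran\Pi_\pm$ of the first chaos. Relative to the product of its marginals, $\Gamma_\#\gamma$ therefore has the covariance operator
\[
(z_-,z_+)\mapsto(z_-+\Pi_-z_+,\ z_++\Pi_+z_-).
\]
Relative to $\Gamma^+_\#\gamma$, the measure $\Gamma^+_\#\gin_\sigma$ has the covariance operator $\Id-\Pi_+\Pi_-\Pi_+$ on $\ran\Pi_+$. Both operators are invertible finite-rank perturbations of the identity, so (ii) follows from the Feldman--H\'ajek theorem.
\end{proof}

We need two more facts. In the first, $(\cdot)_1$ denotes the velocity component.

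\begin{lemma}[Absence of radiation]\label{lem:norad}
If $z\in\ran\Pi_+$, then $\|(S(t)z)_1\|_{L^2(u<\tau)}\to0$ as $t\to\infty$. If $z\in\ran\Pi_-$, then $\|(S(t)z)_1\|_{L^2(v>\sigma)}\to0$ as $t\to-\infty$. The norms are taken in $r$ at fixed time $t$.
\end{lemma}

\begin{proof}
For a test function $f$ supported in the interior of $J^+_\tau$, let $z_f:=\int S(-t)(0,f(t))\,dt$. Then $\langle z_f,\eta\rangle_H=\iint f\,\partial_t\lin_\eta$. If $\eta$ is orthogonal to all $z_f$, then $g_\eta^{(k+1)}=0$ on $(\tau,\infty)$ and thus $\eta\in\Z^+$. Hence the $z_f$ are dense in $\ran\Pi_+$. For large $t$, finite speed of propagation shows that $S(t)z_f$ vanishes where $u<\tau$. The first claim follows since $S(t)$ is unitary, and the second follows by time reversal.
\end{proof}

\begin{definition}[Roughness]
We call $\omega\in E$ \emph{rough after $\sigma$} if
\begin{equation}\label{eq:rough}
\limsup_{\epsilon\downarrow0}\epsilon^{-4/5}|p_\omega(s+\epsilon)-p_\omega(s)|=\infty\qquad\text{for almost every }s>\sigma.
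\end{equation}
\end{definition}

\begin{lemma}[Roughness]\label{lem:rough}
If $\omega$ is rough after $\sigma$, then so is every element of $\omega+H$. For each $\omega_0\in E$, the datum $\omega_0+\omega$ is rough after $\sigma$ for $\gin_\sigma$-almost every $\omega$. In particular, $\gamma$-almost every $\omega$ is rough after $\sigma$.
\end{lemma}

\begin{proof}
The first claim holds because $p_\eta$ is differentiable almost everywhere when $\eta\in H$. Now fix $s>\sigma$ and $g_0\in C_c^\infty((0,2))$ with $g_0^{(k-1)}(1)=1$. For small $\epsilon>0$, define $\eta\in\Z^-_\sigma$ by $g_\eta(t)=\epsilon^{k-1/2}g_0((t-s)/\epsilon)$. Then $\|\eta\|_H\lesssim1$, and \eqref{eq:dA} and \eqref{eq:side} give
\[
p_\eta(s+\epsilon)-p_\eta(s)=\tfrac12\epsilon^{1/2}+O_s(\epsilon).
\]
Under $\gin_\sigma$, the increment of $p_{\omega_0+\omega}$ over $[s,s+\epsilon]$ is therefore Gaussian with variance $\gtrsim\epsilon$. The probability that its absolute value is at most $M\epsilon^{4/5}$ is $O(M\epsilon^{3/10})$. So the limit superior in \eqref{eq:rough} is almost surely infinite for each $s$, and Fubini's theorem gives the second claim. The last claim follows since $\gin_\sigma$ is a convolution factor of $\gamma$.
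\end{proof}

\section{Dynamics between the cones}\label{sec:wedge}

We now fix $T>0$ and consider the wedge
\[
W:=\{u<T,\ v>-T\}=\{r-1>|t|-T\}.
\]
Let $X^-(\omega)$ and $X^+(\omega)$ be the traces on $\{v=-T\}$ and $\{u=T\}$ of the solution $\psi$ of \eqref{eq:psi} with data $\omega$. By Lemma \ref{lem:char}, $X^\pm$ generates $\F^\pm_{\pm T}$. The main proposition of this section compares $X^\pm$ with the linear traces $\Gamma^\pm$ for $(\sigma,\tau)=(-T,T)$. The term ``$H$-$C^1$'' is defined in Appendix \ref{app}.

\begin{proposition}[Wave operators in the wedge]\label{prop:K}
There are $H$-$C^1$ maps $K^\pm\colon E\to H$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For all $\omega\in E$, it holds that $X^\pm(\omega)=\Gamma^\pm(\omega+K^\pm(\omega))$ and $|\psi|\lesssim_\omega r^{3/5}$ in $W$.
\item Let $q:=1_W\lambda r^{-2}(\cos(2\phi)-1)$ and $A(t)\eta:=-S(-t)(0,q(t)\lin_\eta(t))$. Let $U$ solve $\dot U=AU$ with $U(0)=\Id$. Then $\int_\R\|A(t)\|_{\HS}\,dt<\infty$ and
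\[
\Lambda^\pm:=\Id+DK^\pm(\omega)=\lim_{t\to\pm\infty}U(t).
\]
In particular, $\Lambda^\pm$ is invertible.
\item It holds that $X^\pm_\#\mu\simeq\Gamma^\pm_\#\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Setup.} Let $N(r,\psi):=F(r,\psi)-\lambda r^{-2}\psi$. Then $N(r,0)=0$ and $\partial_\psi N=\lambda r^{-2}(\cos(2Q+2\psi/r)-1)$. Since $|Q-n\pi|\lesssim r^{-2}$, we have
\begin{equation}\label{eq:N}
|\partial_\psi N|\leq2\lambda r^{-2}\qquad\text{and}\qquad|\partial_\psi^jN|\lesssim r^{-4}(1+|\psi|)^{3-j}\quad\text{for }j=0,1,2.
\end{equation}
We switch off $N$ outside of $W$. In the interaction picture, this leads to the ordinary differential equation
\begin{equation}\label{eq:ODE}
\dot y=V(t,\omega+y),\qquad y(0)=0,\qquad V(t,\omega):=-S(-t)\big(0,1_WN(r,\lin_\omega(t))\big),
\end{equation}
in $H$. By the first bound in \eqref{eq:N}, the right-hand side is globally Lipschitz in $y$. So \eqref{eq:ODE} has a global solution, which depends continuously on $\omega$. The function $\psi^W(t):=\lin_{\omega+y(t)}(t)$ solves
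\[
\Box\psi^W+\lambda r^{-2}\psi^W+1_WN(r,\psi^W)=0,
\]
and $\psi^W=\psi$ in $\overline W$ by finite speed of propagation.

In $W$, we have $r\gtrsim\langle t\rangle$. For $\|\omega\|_E,\|\omega'\|_E\leq M$, Lemma \ref{lem:growth} and \eqref{eq:N} give $|N|\lesssim_Mr^{-11/5}$ and $|\partial_\psi N|\lesssim_Mr^{-14/5}$ there. Together with \eqref{eq:HS}, this yields
\begin{equation}\label{eq:V}
\|V(t,\omega)\|_H+\|DV(t,\omega)\|_{\HS}+\frac{\|DV(t,\omega)-DV(t,\omega')\|_{\HS}}{\|\omega-\omega'\|_E}\lesssim_M\langle t\rangle^{-3/2}.
\end{equation}

\emph{Step 2: A uniform bound.} We claim that $\sup_t\|y(t)\|_H\lesssim_M1$ whenever $\|\omega\|_E\leq M$. First replace $W$ in \eqref{eq:ODE} by $W':=\{r>R+|t|\}$. This improves the right-hand side of \eqref{eq:V} to $(R+|t|)^{-3/2}$. If $R=R(M)$ is large, a continuity argument shows that the corresponding solution stays in the unit ball of $H$. By finite speed of propagation, $\psi^W=\psi^{W'}$ in $W'$. So the part of the source in \eqref{eq:ODE} which is supported in $W'$ has norm $O_M(\langle t\rangle^{-3/2})$.

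Each time slice of $W\backslash W'$ has length at most $R+T$. On it, we use
\[
|N|\leq2\lambda r^{-2}|\psi^W|\lesssim\langle t\rangle^{-7/5}(M+\|y\|_H).
\]
Altogether, $\|\dot y\|_H\lesssim_M\langle t\rangle^{-7/5}(1+\|y\|_H)$, and the claim follows from Gronwall's inequality.

\emph{Step 3: Conclusion.} By Step 2 and \eqref{eq:V}, the limits $K^\pm(\omega):=\lim_{t\to\pm\infty}y(t)$ exist. They are Borel in $\omega$. The bounds \eqref{eq:V} are integrable in time, so we may differentiate \eqref{eq:ODE} with respect to $\omega$ in the directions of $H$. This gives (ii), and shows that $DK^\pm$ is Lipschitz in the Hilbert--Schmidt norm on bounded sets.

The growth bound in (i) follows from Step 2 and Lemma \ref{lem:growth}. The difference $\lin_{\omega+K^+(\omega)}-\psi^W$ at time $t$ is a superposition of linear waves whose data at times $t'\geq t$ are supported in $\{u\leq T\}$. It therefore vanishes in $J^+_T$. This proves (i) for $X^+$, and $X^-$ is treated in the same way.

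For (iii), we show that $\Id+K^\pm$ is surjective. Given $\omega'\in E$, the bounds \eqref{eq:V} and the contraction mapping principle give a solution of $\dot y=V(t,\omega'+y)$ near $t=\pm\infty$ with $y(\pm\infty)=0$. It extends to all times by the global Lipschitz bound. Then $\omega:=\omega'+y(0)$ satisfies $\omega+K^\pm(\omega)=\omega'$. Theorem \ref{thm:UZ} now yields $(\Id+K^\pm)_\#\gamma\simeq\gamma$, and (iii) follows from (i) and Lemma \ref{lem:class}.
\end{proof}

\section{Non-radiative solutions}\label{sec:nonrad}

This section contains the main step of the proof. We treat two cases at once, which are needed for Theorem \ref{thm:main} and Theorem \ref{thm:return}, respectively.
\begin{enumerate}[label=(\alph*)]
\item We take $\sigma=-T$, $\Lambda_-:=\Lambda^-$, and $\vartheta:=1$.
\item We take $0\leq\sigma<T$, $\Lambda_-:=\Id$, and $\vartheta:=1_{\{t\geq0\}}$.
\end{enumerate}
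In both cases, $\Pi_\pm$ are the projections from Section \ref{sec:Gauss} for the pair $(\sigma,T)$.

\begin{proposition}[Surjectivity]\label{prop:onto}
If $\omega$ is rough after $\sigma$, then the map
\[
H\to\ran\Pi_-\times\ran\Pi_+,\qquad\eta\mapsto(\Pi_-\Lambda_-\eta,\ \Pi_+\Lambda^+\eta),
\]
is surjective.
\end{proposition}

The map $(\Pi_-,\Pi_+)$ is surjective by Proposition \ref{prop:Gauss}.(i). The map in Proposition \ref{prop:onto} is a compact perturbation of it and hence has closed range. It therefore suffices to consider $z_\pm\in\ran\Pi_\pm$ with
\[
(\Lambda^+)^*z_+=(\Lambda_-)^*z_-=:z_0
\]
and to prove that $z_\pm=0$.

We replace $q$ by $\vartheta q$ in the definitions of $A$ and $U$. Then $U(+\infty)=\Lambda^+$ and $U(-\infty)=\Lambda_-$ in both cases. We define
\[
z(t):=(U(t)^*)^{-1}z_0,\qquad\chi(t):=(S(t)z(t))_1,\qquad a:=\lambda r^{-2}+\vartheta q.
\]
Then $z(t)\to z_\pm$ as $t\to\pm\infty$, and $\chi$ is bounded and continuous with values in $L^2$.

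Let $\varphi\in C_c^\infty(\R\times[1,\infty))$ vanish at $r=1$, and put $\eta(t):=S(-t)(\varphi,\partial_t\varphi)$. Since $\dot z=-A^*z$, we obtain
\begin{equation}\label{eq:weak}
0=\int\frac{d}{dt}\langle z,\eta\rangle_H\,dt=\int\langle z,\dot\eta-A\eta\rangle_H\,dt=\iint\chi\,(\Box+a)\varphi\,dr\,dt.
\end{equation}
In the region $\Omega:=\{u<T,\ v>\sigma\}\subseteq W$, the potential is $a=\lambda r^{-2}(1-\vartheta+\vartheta\cos(2\phi))$. By Lemma \ref{lem:norad}, $\chi$ does not radiate through $\Omega$:
\begin{equation}\label{eq:norad}
\lim_{t\to\pm\infty}\|1_\Omega\,\chi(t)\|_{L^2}=0.
\end{equation}

\begin{lemma}[Integral equation]\label{lem:integral}
The function $\chi$ is bounded and Lipschitz on $\overline\Omega$, where it satisfies
\begin{equation}\label{eq:integral}
\chi[u,v]=\frac14\int_{-\infty}^u\int_v^\infty(a\chi)[u',v']\,dv'du'.
\end{equation}
Furthermore, $\chi[s,s]=0$ for $\sigma<s<T$.
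\end{lemma}

\begin{proof}
In $\Omega$, we have $|a|\leq\lambda r^{-2}$ and $r\gtrsim\langle t\rangle$. By Cauchy--Schwarz,
\[
\iint_\Omega|a\chi|\lesssim\int\langle t\rangle^{-3/2}\|\chi(t)\|_{L^2}\,dt<\infty.
\]
So the right-hand side $\tilde\chi$ of \eqref{eq:integral} is bounded and continuous, and it tends to zero as $v\to\infty$ or $u\to-\infty$. By \eqref{eq:weak}, $\partial_u\partial_v(\chi-\tilde\chi)=0$ in $\Omega$. Hence $\chi-\tilde\chi=f_1(u)+f_2(v)$ with locally square integrable $f_1$ and $f_2$.

By \eqref{eq:norad}, $f_2(2t-\cdot)\to-f_1$ in $L^2_{\mathrm{loc}}((-\infty,T))$ as $t\to\infty$. Replacing $t$ by $t+\epsilon$ shows that $f_1$ is invariant under translations and hence constant. In the same way, $f_2$ is constant. By \eqref{eq:norad}, the two constants sum to zero. This proves \eqref{eq:integral} and the boundedness of $\chi$. Since $r^{-2}$ is integrable along null rays, \eqref{eq:integral} then shows that $\chi$ is Lipschitz.

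Finally, we insert $\varphi=\varphi_0(t)(r-1)\varphi_1((r-1)/\epsilon)$ into \eqref{eq:weak}. Here $\varphi_0\in C_c^\infty((\sigma,T))$, and $\varphi_1$ is a cut-off which equals one near zero. Letting $\epsilon\to0$ gives $\int\chi(t,1)\varphi_0(t)\,dt=0$.
\end{proof}

\begin{lemma}[Vanishing on a strip]\label{lem:strip}
If $\omega$ is rough after $\sigma$, then $\chi=0$ in $\{\sigma<u<T\}$.
\end{lemma}

\begin{proof}
Let $a_0:=a$, and for $j\geq1$ let
\[
a_j:=\vartheta\lambda r^{-2}\Re\big((2i/r)^je^{2i\phi}\big).
\]
Since $\phi=Q+\psi/r$, the function $a_{j+1}$ is the derivative of $a_j$ with respect to $\psi$. For $\sigma<s<T$, we integrate along the incoming and the outgoing ray through the boundary point $(s,1)$:
\[
I_j(s):=\int_{-\infty}^s(a_j\chi)[u,s]\,du,\qquad O_j(s):=\int_s^\infty(a_j\chi)[s,v]\,dv.
\]
In this proof, constants may depend on $j$, $\omega$, and $\chi$.

\emph{Step 1: Increments.} Let $\sigma<s<s'<T$ with $\epsilon:=s'-s\leq1$. Put $\Delta:=p(s')-p(s)$, so that $|\Delta|\lesssim\epsilon^{2/5}$. By \eqref{eq:dA}, $\psi[s,s']=\Delta+O(\epsilon)$. Using \eqref{eq:rect} and $|F|\leq\lambda/r$, we obtain for $u\leq s$ and $v\geq s'$ that
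\begin{align*}
\psi[u,s']-\psi[u,s]&=\Delta+O(\epsilon\log(2r)),\\
\psi[s',v]-\psi[s,v]&=-\Delta+O(\epsilon\log(2r)).
\end{align*}
Regard $a_j$ as a function of $(r,\psi)$. Its first two $\psi$-derivatives are $O(r^{-2})$. So is its $r$-derivative, because $|\psi|\lesssim r^{3/5}$ in $W$. Since $\chi$ is bounded and Lipschitz, Taylor's theorem yields
\[
(a_j\chi)[u,s']-(a_j\chi)[u,s]=(a_{j+1}\chi)[u,s]\,\Delta+O\big(\epsilon^{4/5}r^{-2}\log^2(2r)\big).
\]
In case (b), we must exclude a $u$-interval of length $\epsilon$ on which $\vartheta$ jumps. This interval and the moving endpoint contribute $O(\epsilon)$ to the integral. We argue in the same way on the outgoing rays and arrive at
\begin{equation}\label{eq:increments}
\begin{aligned}
I_j(s')-I_j(s)&=I_{j+1}(s)\,\Delta+O(\epsilon^{4/5}),\\
O_j(s')-O_j(s)&=-O_{j+1}(s)\,\Delta+O(\epsilon^{4/5}).
\end{aligned}
\end{equation}
In particular, all $I_j$ and $O_j$ are continuous.

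\emph{Step 2: A sequence of identities.} We claim that
\begin{equation}\label{eq:IO}
I_j=(-1)^jO_j\quad\text{on }(\sigma,T)\qquad\text{for all }j\geq0.
\end{equation}
By Lemma \ref{lem:integral}, $0=\frac{d}{ds}\chi[s,s]=\frac14(O_0(s)-I_0(s))$, which is the case $j=0$. If \eqref{eq:IO} holds for $j$, then \eqref{eq:increments} gives
\[
\big(I_{j+1}(s)-(-1)^{j+1}O_{j+1}(s)\big)\big(p(s+\epsilon)-p(s)\big)=O(\epsilon^{4/5}).
\]
By \eqref{eq:rough}, the first factor vanishes for almost every $s$. By continuity, it vanishes for every $s$.

\emph{Step 3: A moment problem.} Fix $s$. For a function $f$, we write $f_{\mathrm{in}}(s,r):=f(s-r+1,r)$ and $f_{\mathrm{out}}(s,r):=f(s+r-1,r)$. Note that $\vartheta_{\mathrm{out}}=1$. We consider the bounded function
\[
\Xi:=(\vartheta e^{2i\phi}\chi)_{\mathrm{in}}-(e^{-2i\phi}\chi)_{\mathrm{out}}.
\]
In the variable $x=1/r$, the identities \eqref{eq:IO} for $j\geq1$ read
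\[
\Re\int_0^1(2ix)^j\,\Xi\,dx=0.
\]
Thus both $x^2\Re\Xi$ and $x\Im\Xi$ are orthogonal on $(0,1)$ to all polynomials in $x^2$. By the Weierstrass theorem, $\Xi=0$ wherever it is continuous.

\emph{Step 4: Conclusion.} Suppose that $\chi_{\mathrm{out}}$ does not vanish identically. Then there is an open disc in the $(s,r)$-plane on which $\chi_{\mathrm{out}}\neq0$ and $\vartheta_{\mathrm{in}}$ is constant. On this disc, $\Xi=0$ forces $e^{2i(\phi_{\mathrm{in}}+\phi_{\mathrm{out}})}$ to be real. Hence $\phi_{\mathrm{in}}+\phi_{\mathrm{out}}$ is constant there, and $\psi_{\mathrm{in}}+\psi_{\mathrm{out}}$ is smooth. By \eqref{eq:dA}, the function
\[
p\big(s+2(r-1)\big)-p\big(s-2(r-1)\big)
\]
is then Lipschitz on the disc. Keeping $s-2(r-1)$ fixed, we see that $p$ is Lipschitz on a subinterval of $(\sigma,\infty)$. This contradicts \eqref{eq:rough}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:onto}]
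By Lemma \ref{lem:strip}, the function $1_{\{u\geq T\}}\chi$ also satisfies \eqref{eq:weak}. It lies in $L^\infty_tL^2_r$ and vanishes for $t<T$. Since $a$ is bounded, odd reflection across $r=1$, d'Alembert's formula, and Gronwall's inequality show that it vanishes identically. Together with \eqref{eq:norad}, this gives $\|\chi(t)\|_{L^2}\to0$ as $t\to\infty$. Hence $\|(S(t)z_+)_1\|_{L^2}\to0$.

On the other hand, the spectral theorem shows that the time averages of $\|(S(t)z_+)_1\|_{L^2}^2$ converge to $\frac12\|z_+\|_H^2$. Thus $z_+=0$ and $z_0=0$. Since $\Lambda_-$ is invertible, $z_-=0$ as well.
\end{proof}

\section{The past and the future}\label{sec:past}

We now turn Proposition \ref{prop:onto} into two statements about measures.

\begin{proposition}[Absolute continuity]\label{prop:ac}
For every $T>0$, it holds that $(X^-,X^+)_\#\mu\ll X^-_\#\mu\otimes X^+_\#\mu$.
\end{proposition}

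\begin{proposition}[No common information]\label{prop:Hopf}
Let $T>0$, and let $f$, $f_-$, and $f_+$ be Borel functions with $f=f_-\circ X^-=f_+\circ X^+$ almost surely with respect to $\mu$. Then $f$ is almost surely constant.
\end{proposition}

Both proofs use the following lemma, which reduces submersions to local diffeomorphisms.

\begin{lemma}[Submersions]\label{lem:sub}
Let $\gamma'$ be a centered Gaussian measure on $E$ with Cameron--Martin space $H'$, and let $H_0\subseteq H'$ be a closed subspace. There is a countable family $\mathscr B$ of continuous finite-rank operators $E\to H_0$ with the following properties. Let $K\colon E\to H'$ be $H'$-$C^1$.
\begin{enumerate}[label=(\roman*)]
\item If $\omega$ satisfies
\begin{equation}\label{eq:transversal}
(\Id+DK(\omega))H'+H_0=H',
\end{equation}
then $\Id+DK(\omega)+B$ is invertible on $H'$ for some $B\in\mathscr B$.
\item If \eqref{eq:transversal} holds $\gamma'$-almost surely and $G$ is a continuous linear map on $E$ which vanishes on $H_0$, then $(G\circ(\Id+K))_\#\gamma'\ll G_\#\gamma'$.
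\end{enumerate}
\end{lemma}

\begin{proof}
Since $E^*$ is dense in $(H')^*$, we can choose $\mathscr B$ such that its restrictions to $H'$ are norm-dense among the finite-rank operators $H'\to H_0$. The operator $\Id+DK(\omega)$ is Fredholm of index zero. By \eqref{eq:transversal}, its range has a complement inside $H_0$. Adding a finite-rank operator which maps its kernel onto this complement, and which vanishes on the orthogonal complement of the kernel, makes it invertible. Invertibility is an open condition, so (i) follows.

For (ii), let $M_B$ be the set on which $\Id+DK+B$ is invertible. By Theorem \ref{thm:UZ}, $(\Id+K+B)_\#(\gamma'|_{M_B})\ll\gamma'$. We apply $G$, use $GB=0$, and recall that the countably many sets $M_B$ cover $E$ up to a null set.
\end{proof}

For the rest of this section, we let $(\sigma,\tau)=(-T,T)$, $\gamma'=\gamma$, and $H_0=\Z^-\cap\Z^+$. By Lemma \ref{lem:class}, $\mu$ and $\gamma$ have the same null sets.

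\begin{proof}[Proof of Proposition \ref{prop:ac}]
Let $K:=\theta_-K^-+\theta_+K^+$. On $H$, we have $\Gamma^\pm\theta_\mp=0$ and $\Gamma^\pm\theta_\pm=\Gamma^\pm$, and likewise with $\Pi_\pm$ in place of $\Gamma^\pm$. Proposition \ref{prop:K} therefore gives
\[
(X^-,X^+)=\Gamma\circ(\Id+K)\qquad\text{and}\qquad\Pi_\pm(\Id+DK)=\Pi_\pm\Lambda^\pm.
\]
By case (a) of Proposition \ref{prop:onto}, condition \eqref{eq:transversal} holds for every $\omega$ which is rough after $-T$. By Lemma \ref{lem:rough}, it holds almost surely. Lemma \ref{lem:sub}, Proposition \ref{prop:Gauss}, and Proposition \ref{prop:K}.(iii) now yield
\[
(X^-,X^+)_\#\mu\ll\Gamma_\#\gamma\simeq\Gamma^-_\#\gamma\otimes\Gamma^+_\#\gamma\simeq X^-_\#\mu\otimes X^+_\#\mu.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Hopf}]
By the Gaussian zero-one law, it suffices to fix $\zeta\in H$ and to prove that $f(\omega+\zeta)=f(\omega)$ almost surely. The idea is to connect nearby points through a third point which has the future of one and the past of the other.

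\emph{Step 1: Small shifts.} For $B\in\mathscr B$ and $s\in\R$, we define
\[
\Theta_{B,s}(\omega):=\omega+\theta_+K^+(\omega)+\theta_-\big(s\zeta+K^-(\omega+s\zeta)\big)+B\omega.
\]
This is an $H$-$C^1$ perturbation of the identity, and
\begin{equation}\label{eq:Theta}
\Gamma\,\Theta_{B,s}(\omega)=\big(X^-(\omega+s\zeta),X^+(\omega)\big).
\end{equation}
Let $M_{B,s}$ be the set on which $D\Theta_{B,s}$ is invertible, and let
\[
G_s:=\bigcup_{B\in\mathscr B}\big\{\omega\in M_{B,s}\colon\Theta_{B,s}(\omega)\in\Theta_{B,0}(M_{B,0})\big\}.
\]
We claim that, for each fixed $s$,
\begin{equation}\label{eq:small}
f(\omega+s\zeta)=f(\omega)\qquad\text{for almost every }\omega\in G_s.
\end{equation}
Let $Y:=\{\omega\colon f_-(\Gamma^-\omega)\neq f_+(\Gamma^+\omega)\}$. By \eqref{eq:Theta} and our assumption, $\Theta_{B,0}^{-1}(Y)$ is a null set. By Theorem \ref{thm:UZ}, $Y\cap\Theta_{B,0}(M_{B,0})$ is contained in a Borel null set. By Theorem \ref{thm:UZ} again, the preimage of that set under $\Theta_{B,s}$ meets $M_{B,s}$ in a null set. Using \eqref{eq:Theta}, we obtain $f_-(X^-(\omega+s\zeta))=f_+(X^+(\omega))$ for almost every $\omega\in G_s$. Together with the Cameron--Martin theorem, this proves \eqref{eq:small}.

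\emph{Step 2: Covering a segment.} Let $\omega$ be rough after $-T$ and let $s_0\in[0,1]$. By Lemma \ref{lem:rough}, $\omega+s_0\zeta$ is rough as well. As in the previous proof, it lies in $M_{B,0}$ for some $B$. By the inverse function theorem in $\omega+H$, the set $\Theta_{B,0}(M_{B,0})$ contains an $H$-ball around $\Theta_{B,0}(\omega+s_0\zeta)$.

Both $\Theta_{B,s}(\omega+s'\zeta)-\omega\in H$ and $D\Theta_{B,s}(\omega+s'\zeta)$ are continuous in $(s,s')$. Hence $\omega+s'\zeta\in G_s$ for all $(s,s')$ near $(0,s_0)$. By compactness, there is an integer $m$ such that $\omega+s'\zeta\in G_{1/m}$ for all $s'\in[0,1]$.

\emph{Step 3: Conclusion.} By \eqref{eq:small} and the Cameron--Martin theorem, almost every $\omega$ has the following property for all integers $0\leq j<m$: if $\omega+\frac jm\zeta\in G_{1/m}$, then $f(\omega+\frac{j+1}m\zeta)=f(\omega+\frac jm\zeta)$. Choosing $m$ as in Step 2 gives $f(\omega+\zeta)=f(\omega)$.
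\end{proof}

\section{Proof of Theorem \ref{thm:main}, Theorem \ref{thm:return}, and Corollary \ref{cor:dense}}

We use below that $\Phi_t^{-1}\F^\pm_\tau=\F^\pm_{\tau+t}$. We also use that the $\sigma$-algebras $\F^+_{-L}\cap\F^-_L$ generate the Borel $\sigma$-algebra of $E$ as $L\to\infty$, since they determine the initial data on larger and larger intervals.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) follows from Proposition \ref{prop:ac} and Lemma \ref{lem:char}.

\emph{Weak mixing.} Let $f\in L^2(\mu)$ be an eigenfunction of the flow. By invariance, the distance from $f$ to $L^2(\F^+_\tau)$ does not depend on $\tau$. It tends to zero as $\tau\to-\infty$, so it is zero. In the same way, $f\in L^2(\F^-_\tau)$ for all $\tau$. By Proposition \ref{prop:Hopf}, $f$ is constant. The flow is therefore weakly mixing, and so $\Phi_t\times\Phi_t$ is ergodic with respect to $\mu\otimes\mu$.

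\emph{Proof of (ii).} On $E\times E$, let $\mathcal G_T:=\F^-_{-T}\otimes\F^+_T$, and let $\mu_\Delta$ be the image of $\mu$ under $\omega\mapsto(\omega,\omega)$. By (i), $\mu_\Delta$ has a density $\varrho_T$ with respect to $\mu\otimes\mu$ on $\mathcal G_T$, and $\beta(T)=\frac12\|\varrho_T-1\|_{L^1}$. By the reverse martingale theorem, $\varrho_T$ converges in $L^1$ to the density $\varrho_\infty$ on $\mathcal G_\infty:=\bigcap_T\mathcal G_T$. The product flow preserves $\mathcal G_\infty$, $\mu_\Delta$, and $\mu\otimes\mu$. Hence it preserves $\varrho_\infty$, and ergodicity gives $\varrho_\infty=1$.

\emph{Proof of (iii).} Choose an increasing generating sequence of finite partitions, each of which is measurable with respect to some $\F^+_{-L}\cap\F^-_L$. By (ii), each of them is weak Bernoulli for $\Phi_t$ whenever $t\neq0$. By Theorem \ref{thm:Orn}, $\Phi_t$ is Bernoulli.

It remains to compute the entropy. Fix $t>2$ with $\beta(t/2-1)\leq1/2$. The random variable $\psi(0,2)$ is $\F^+_{-1}\cap\F^-_1$-measurable and has no atoms. For any integer $M$, it therefore defines a partition $\mathcal P$ into $M$ sets of equal measure. Conditionally on $\F^-_{1-t}$, the distribution of $\mathcal P$ has expected total variation distance at most $1/2$ from the uniform distribution. By Fano's inequality, the conditional entropy of $\mathcal P$ given $\F^-_{1-t}$ is at least $\frac12\log M-\log2$. This is a lower bound for the entropy of $\Phi_t$, and $M$ is arbitrary. The shift of white noise is also a Bernoulli flow of infinite entropy, so the isomorphism follows from Theorem \ref{thm:Orn}.
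\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:return}]
We use the notation of Section \ref{sec:Gauss} with $(\sigma,\tau)=(L,T)$. Here $T>L$ is so large that $\Gamma^+\omega_0=\Gamma^+\kappa$ for some $\kappa\in H$. Let $H':=\Z^-$, let $H_0:=\Z^-\cap\Z^+$, and define the $H'$-$C^1$ map
\[
K(\omega):=\theta_+\big(\kappa+K^+(\omega_0+\omega)\big)\in H'.
\]
By Proposition \ref{prop:K}, $X^+(\omega_0+\omega)=\Gamma^+(\omega+K(\omega))$.

We verify \eqref{eq:transversal} when $\omega_0+\omega$ is rough after $L$, which holds $\gin_L$-almost surely by Lemma \ref{lem:rough}. Let $\eta'\in H'$. By case (b) of Proposition \ref{prop:onto}, there is an $\eta$ with $\Pi_-\eta=0$ and $\Pi_+\Lambda^+\eta=\Pi_+\eta'$. Then $\eta\in H'$ and $(\Id+DK(\omega))\eta-\eta'\in H_0$, as required. Lemma \ref{lem:sub}, Proposition \ref{prop:Gauss}, and Proposition \ref{prop:K}.(iii) give
\[
X^+_\#\mu'\ll\Gamma^+_\#\gin_L\simeq\Gamma^+_\#\gamma\simeq X^+_\#\mu.
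\]
Thus $\mu'$ has a density $\varrho$ with respect to $\mu$ on $\F^+_T$.

By Theorem \ref{thm:main}.(ii), every event in $\bigcap_t\F^+_t$ is $\mu$-independent of every $\F^-_s$, and hence of itself. The reverse martingale theorem now shows that
\[
\sup_{A\in\F^+_t}|\mu'(A)-\mu(A)|=\tfrac12\big\|\mathbb E_\mu[\varrho\,|\,\F^+_t]-1\big\|_{L^1(\mu)}\to0\qquad\text{as }t\to\infty.
\]
The last assertion follows because the solution at time $t$, restricted to $[1,R]$, is $\F^+_{t-R}$-measurable.
\end{proof}

\begin{remark}[Compactly supported data]\label{rem:compact}
If $\omega_0\in E$ has compact support, then $p_{\omega_0}(s)$ is constant for $|s|\geq R$, for some $R$. So $p(v)-p(u)$ is bounded and supported in $\{|u|\leq R\}\cup\{|v|\leq R\}$. Its difference from $\lin_{\omega_0}$ solves \eqref{eq:lin} with zero data and a source in $L^1_tL^2_r$ which vanishes in a future cone. As in the proof of Proposition \ref{prop:K}.(i), $\lin_{\omega_0}$ agrees with a finite-energy linear wave in that cone.
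\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
We apply Birkhoff's theorem to a countable convergence-determining family of bounded continuous functions on $E$. This gives the weak convergence. The half-orbits are dense because $\mu$ has full support. By Lemma \ref{lem:class}, an invariant probability measure which is absolutely continuous with respect to $\gamma$ has an invariant density with respect to $\mu$. By ergodicity, this density equals one.
\end{proof}

\appendix
\section{Elements of probability and ergodic theory}\label{app}

Throughout, $\gamma'$ is a centered Gaussian measure on a separable Banach or Fr\'echet space $E'$, with Cameron--Martin space $H'$. The following facts can be found in \cite{Bo98}.

\begin{lemma}[Gaussian measures]\label{lem:Gauss-facts}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item (Cameron--Martin) Translations by elements of $H'$ preserve $\gamma'$-null sets. The support of $\gamma'$ is the closure of $H'$.
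\item An orthogonal decomposition $H'=H_1\oplus H_2$ represents $\gamma'$ as the convolution of Gaussian measures on $E'$ with Cameron--Martin spaces $H_1$ and $H_2$.
\item (Zero-one law) If $f$ is measurable and $f(\cdot+\zeta)=f$ almost surely for each $\zeta\in H'$, then $f$ is almost surely constant.
\item (Feldman--H\'ajek) A centered Gaussian measure is equivalent to $\gamma'$ if its covariance relative to $\gamma'$ is an invertible operator which differs from the identity by a Hilbert--Schmidt operator.
\end{enumerate}
\end{lemma}

We call a Borel map $K\colon E'\to H'$ an \emph{$H'$-$C^1$ map} if, for every $\omega$, the map $\eta\mapsto K(\omega+\eta)$ is Fr\'echet differentiable on $H'$ and its derivative $DK(\omega+\eta)$ is Hilbert--Schmidt and continuous in $\eta$ in the Hilbert--Schmidt norm. The next theorem builds on work of Ramer and Kusuoka.

\begin{theorem}[\"Ust\"unel--Zakai \cite{UZ94}, {\cite[Chapter 3]{UZ00}}]\label{thm:UZ}
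Let $E'$ be a Banach space, let $K$ be $H'$-$C^1$, and let $\Theta:=\Id+K$. Let $M$ be the set on which $\Id+DK$ is invertible. There is a measurable function $j$, which is almost surely positive on $M$, such that
\[
\int_Mf(\Theta(\omega))\,j(\omega)\,d\gamma'(\omega)=\int f(\omega)\,\#\big(M\cap\Theta^{-1}\{\omega\}\big)\,d\gamma'(\omega)
\]
for all Borel $f\geq0$. In particular, for every Borel set $Y$, the set $M\cap\Theta^{-1}(Y)$ is null if and only if $Y\cap\Theta(M)$ is null.
\end{theorem}

A finite partition is \emph{weak Bernoulli} for an automorphism if the associated stationary process is absolutely regular. A flow is \emph{Bernoulli} if its time-one map is isomorphic to a Bernoulli shift, possibly of infinite entropy.

\begin{theorem}[Friedman--Ornstein \cite{FO70}, Ornstein \cite{O74}]\label{thm:Orn}
A weak Bernoulli partition generates a Bernoulli factor. An automorphism of a Lebesgue space is Bernoulli if its $\sigma$-algebra is generated by an increasing sequence of Bernoulli factors. Two Bernoulli flows with the same entropy, finite or infinite, are isomorphic.
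\end{theorem}

\end{document}
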